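# Maass cusp forms as group homology in every rank, and period functions in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be any lattice in a semisimple Lie group of real rank $r$. We prove that the Maass cusp forms for Γ with a given joint eigenvalue are isomorphic to $H_r(\Gamma,V)$, where $V$ is the smooth spherical principal series. No eigenvalue is excluded. This extends the Bruggeman–Lewis–Zagier correspondence to arbitrary rank. We give two applications. First, we prove the finiteness conjecture of Bunke and Olbrich for congruence lattices of every rank. Second, we identify the Maass cusp forms of the Picard group, and of the reflection group of any ideal right-angled hyperbolic 3-polyhedron, with the eigenfunctions of an explicit finite-term transfer operator.

## 1. Introduction

### 1.1 Previous results

Lewis and Zagier [LZ] identified the Maass cusp forms for $\mathrm{PSL}_2(\mathbb Z)$ with solutions of a three-term equation, and thereby with eigenfunctions of Mayer's transfer operator. Bruggeman, Lewis and Zagier [BLZ] showed that for cofinite Fuchsian groups the cusp forms are isomorphic to parabolic cohomology with coefficients in the smooth principal series. This led to transfer operator characterizations for many hyperbolic surfaces [MP, Po].

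Beyond surfaces, the best results known to me are these.

* Bunke and Olbrich [BO1] conjectured that $H^j(\Gamma,M^{-\infty})$ is finite-dimensional and Hausdorff for every torsion-free lattice Γ and the distribution globalization of every Harish-Chandra module $M$. They proved this in rank one, where they also described the cohomology by automorphic and cusp forms. They treated cocompact lattices in [BO2], and left open non-cocompact lattices of higher rank.
* Deitmar and Hilgert [DH] expressed multiplicities of irreducible unitary principal series, for split groups or generic parameters, by a "cuspidal cohomology". That cohomology is defined using the space of cusp forms, so it does not characterize cusp forms in terms of Γ and its module.
* Bruggeman, Choie, Miatello and Pohl [BCMP] treated torsion-free lattices of rank one, for $|\mathrm{Re}\,\nu|<\rho$ and $\nu\notin\frac12\mathbb Z$. They identified cusp forms with a subspace of parabolic cohomology cut out by a boundary condition. Their coefficients are semi-analytic vectors with extension and growth conditions. They ask whether such results can help in studying discretizations of the geodesic flow in dimension at least three.

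### 1.2 Cusp forms in arbitrary rank

Let $G=NAK$ be a connected linear semisimple group without compact factors, with Weyl group $W$. Put $X=G/K$, $o=eK$, $d=\dim X$, $r=\dim A$ and $B=K/Z_K(A)$. For $\lambda\in\mathfrak a^*_{\mathbb C}$ the Poisson kernel is $p_\lambda(go,k)=a^{\lambda+\rho}$, where $k^{-1}g\in NaK$. The smooth spherical principal series is
$$V_\lambda=C^\infty(B),\qquad (gv)(\xi)=p_\lambda(go,\xi)\,v(g^{-1}\xi).$$

For each indivisible positive root α put
$$z_\alpha=\frac{\langle\lambda,\alpha\rangle}{2\langle\alpha,\alpha\rangle},\qquad a_\alpha=\frac{m_\alpha}4+\frac{m_{2\alpha}}2,\qquad b_\alpha=\frac{m_\alpha}4+\frac12 .$$
Let $\mathbf e(\lambda)=\prod_\alpha\Gamma(a_\alpha+z_\alpha)^{-1}\Gamma(b_\alpha+z_\alpha)^{-1}$. Following Helgason, call ν *simple* if $\mathbf e(\nu)\ne0$. Every ν with dominant real part is simple, so every Weyl orbit contains a simple parameter.

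For an invariant differential operator $D\in\mathbb D(X)$, define $\hat D\in\mathbb C[\lambda]^W$ by $Dp_{-\lambda}=\hat D(\lambda)p_{-\lambda}$. Fix algebraically independent generators $D_1,\dots,D_r$ of $\mathbb D(X)$ with $\hat D_i(\nu)=0$. Let $\mathcal K(E)=E\otimes\Lambda^\bullet\mathbb C^r$ be their Koszul chain complex on a $\mathbb D(X)$-module $E$.

Let $\mathcal S(X)$ consist of the smooth functions whose covariant derivatives of all orders are $O(e^{-k\,\mathrm{dist}(x,o)})$ for every $k$. Define $\mathcal S(\Gamma\backslash X)$ in the same way, using Γ-invariant functions and $\delta(x)=\mathrm{dist}(x,\Gamma o)$. The space of Maass cusp forms is
$$\mathrm{Cusp}_\nu(\Gamma)=\{f\in\mathcal S(\Gamma\backslash X):D_1f=\dots=D_rf=0\}.$$
This is the usual space. Cusp forms decay rapidly [HC]. Conversely, the constant terms of an automorphic form are exponential polynomials on the split component, so rapid decay forces them to vanish.

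**Theorem A.** *Let $\Gamma\subset G$ be any lattice and let ν be simple. Then $H_j(\Gamma,V_\nu)\cong H_j\mathcal K(\mathcal S(\Gamma\backslash X))$ for all $j$. In particular $H_j(\Gamma,V_\nu)=0$ for $j>r$, and*
$$\mathrm{Cusp}_\nu(\Gamma)\;\cong\;H_r(\Gamma,V_\nu).$$
*This isomorphism commutes with Hecke operators and is given by the periods of a closed $(d-r)$-form.*

*If Γ is torsion-free, the right side is $H_c^{d-r}(\Gamma\backslash X,V_\nu)$. For the groups of [BCMP] it is the whole parabolic cohomology space $H^{d-1}_{\rm pb}(\Gamma;V_\nu)$, and the isomorphism is their period map up to a nonzero constant.*

Here $H_*$ is ordinary group homology. Lattices have projective resolutions of finite type over $\mathbb C$. So a cusp form for $\mathrm{SL}_n(\mathbb Z)$, for example, is the same as a finite list of smooth functions on the flag manifold that satisfy finitely many finite-term functional equations, modulo trivial solutions.

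In rank one, Theorem A is close to a dual form of [BO1]. It does not reprove the semi-analytic refinement of [BCMP], but it shows that with smooth coefficients none of their side conditions is needed.

### 1.3 The Bunke–Olbrich conjecture

Let $M^\infty$ be the Casselman–Wallach globalization of a Harish-Chandra module $M$.

**Theorem B.**

(i) *For every lattice Γ and every $M$,*
$$H_j(\Gamma,M^\infty)\cong\mathrm{Tor}^{(\mathfrak g,K)}_j(\mathcal S(\Gamma\backslash G),M).$$

(ii) *Let $G=\mathbf G(\mathbb R)^0$ with $\mathbf G$ semisimple over $\mathbb Q$, and let Γ be a congruence subgroup. Then these spaces are finite-dimensional, and $H^j(\Gamma,M^{-\infty})$ is finite-dimensional and Hausdorff, for all $j$ and $M$.*

The congruence hypothesis enters only through a theorem of Franke. We do not prove the conjecture for non-congruence lattices.

### 1.4 A transfer operator in dimension three

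Let $\Pi\subset\mathbb H^3$ be a finite-volume right-angled polyhedron whose vertices are all ideal. We call the vertices *cusps*. Let $\Gamma_\Pi$ be its reflection group. Colour the faces black ($b$) and white ($w$) like a chessboard, and write $b\sim w$ for adjacent faces. A letter $t$ denotes both a face and the reflection in it.

Each face $t$ cuts off a closed disc $D_t\subset\hat{\mathbb C}$, with boundary circle $C_t$. Discs of non-adjacent faces are disjoint or tangent at a common cusp. The sets
$$I_b=D_b,\qquad I_w=D_w\smallsetminus\bigcup_{b\sim w}\mathrm{int}\,D_b$$
tile the sphere. The map $T$ that equals $t$ on $I_t$ is Markov. Indeed $t(I_t)$ is the union of the $I_u$ with $t\to u$, where $t\to u$ holds unless $t=u$, or $t$ is white and adjacent to $u$.

For the regular ideal octahedron, $T$ is the reflective version of A. Schmidt's complex continued fraction studied in [CFHS]. That paper also constructs its invertible extension to geodesics.

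Fix $s\in\mathbb C$ and $\varepsilon=\pm1$. Put $\varepsilon(\gamma)=\varepsilon$ if γ reverses orientation and $\varepsilon(\gamma)=1$ otherwise, and let
$$(\gamma v)(z)=\varepsilon(\gamma)\,|(\gamma^{-1})'(z)|^s\,v(\gamma^{-1}z).\tag{1}$$
The transfer operator of $T$ acts on families $\psi=(\psi_t)$ of functions on the sets $I_t$ by
$$(\mathcal L_s\psi)_u=\sum_{t\to u}t\,\psi_t .$$
A *period function* is a solution of $\mathcal L_s\psi=\psi$ such that:

* each $\psi_t$ is smooth up to the boundary on $I_t$ minus the cusps;
* ψ is bounded on the sphere, meaning $|\psi(z)|\le C(1+|z|^2)^{-\mathrm{Re}\,s}$.

**Theorem C.** *Let $\mathrm{Re}\,s\ge1$. The space of period functions is isomorphic to the space of Maass cusp forms $f$ on $\mathbb H^3$ with $\Delta f=s(2-s)f$ and $f\circ t=\varepsilon f$ for all faces $t$. The isomorphism commutes with the colour-preserving symmetries of Π.*

Every cuspidal eigenvalue has a parameter with $\mathrm{Re}\,s\ge1$. To my knowledge this is the first characterization of this kind above dimension two. We do not construct such an operator for general lattices.

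**The Picard group.** Let Π be the octahedron with cusps $\infty,0,1,i,1+i,\frac{1+i}2$, and colour the face over $\mathbb R$ black. Its colour-preserving symmetry group $\Sigma\cong S_4$ is generated by the maps $1-1/z$, $1+i-z$ and $1-\bar z$.

Both Σ and $\Gamma_\Pi$ lie in $\mathrm{PSL}_2(\mathbb Z[i])\rtimes\langle\bar z\rangle$, and $\Gamma_\Pi$ has index 24 there (see [CFHS]). So that group equals $\Gamma_\Pi\rtimes\Sigma$. Hence *the Maass cusp forms for $\mathrm{PSL}_2(\mathbb Z[i])$ of parity ε under $z\mapsto\bar z$ correspond bijectively to the Σ-invariant period functions.*

Put
$$\psi^c(z)=|2(z-c)|^{-2s}\,\psi\Big(c+\frac1{4(\bar z-\bar c)}\Big).$$
For Σ-invariant ψ the equations reduce to two:
$$\varepsilon\psi(z)=\psi(\bar z+2i)+\psi^{i/2}(z)+\psi^{1+i/2}(z)+\psi^{1/2+i}(z)$$
for $\mathrm{Im}\,z<0$, and
$$\varepsilon\psi(z)=\psi(\bar z)+\psi(\bar z+2i)+\psi(2-\bar z)+\psi^{i/2}(z)+\psi^{1+i/2}(z)+\psi^{1/2}(z)+\psi^{1/2+i}(z)$$
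for $\mathrm{Re}\,z<0$, $0<\mathrm{Im}\,z<1$, $|z-\frac i2|>\frac12$.

The strategy of resolving a representation by Γ-acyclic function spaces comes from [BO1]. The one-sided averages in Section 6 are modelled on [BLZ].

## 2. A resolution of the principal series

Define
$$F_\lambda u=\int_Xu(x)\,p_\lambda(x,\cdot)\,dx,\qquad \mathcal P_\lambda v=\int_Bp_\lambda(\cdot,\xi)\,v(\xi)\,d\xi .$$
The map $F_\lambda:\mathcal S(X)\to V_\lambda$ is $G$-equivariant, and $F_\lambda Du=\hat D(\lambda)F_\lambda u$.

**Proposition 1.** *If ν is simple, then $\mathcal K(\mathcal S(X))$, augmented by $F_\nu$, is a resolution of $V_\nu$.*

Let $\mathcal O$ be the space of entire maps $\Psi:\mathfrak a_{\mathbb C}^*\to C^\infty(B)$ such that, for every $k$, the quantity $(1+|\lambda|)^k\|\Psi(\lambda)\|_{C^k}$ is bounded on the strip $|\mathrm{Re}\,\lambda|\le k$. We use three known results.

**(F1)** Eguchi [Eg] determined the Fourier image of the $L^p$-Schwartz space of $X$ for all $0<p\le2$. Intersecting over $p$ shows that $u\mapsto(F_\lambda u)_\lambda$ is a bijection from $\mathcal S(X)$ onto
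$$\hat{\mathcal S}=\{\Psi\in\mathcal O:\ \mathcal P_{-\lambda}\Psi(\lambda)\text{ is $W$-invariant in }\lambda\}.$$

**(F2)** If ν is simple, the constant function $1$ is cyclic in $V_\nu$ [Ko, He].

**(F3)** There are meromorphic families of intertwiners $J(w,\lambda):V_\lambda\to V_{w\lambda}$ with $J(w,\lambda)1=1$ and $J(w'w,\lambda)=J(w',w\lambda)J(w,\lambda)$. For a simple root α, the operator $J(s_\alpha,\lambda)$ is diagonal in an orthonormal basis of $K$-isotypic vectors that does not depend on λ. Its eigenvalues are
$$\frac{(a_\alpha-z_\alpha)_k\,(b_\alpha-z_\alpha)_l}{(a_\alpha+z_\alpha)_k\,(b_\alpha+z_\alpha)_l},$$
where $k,l\ge0$ grow at most linearly with the highest weight of the $K$-type. This is the reduction to rank one [Sc], combined with the rank-one formula [Ko, JW, He].

The normalization gives $F_{w\lambda}=J(w,\lambda)F_\lambda$ and $\mathcal P_{-w\lambda}J(w,\lambda)=\mathcal P_{-\lambda}$.

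*Proof of Proposition 1.*

**Step 1: the ambient complex.** Put $I=(\hat D_1,\dots,\hat D_r)\subset\mathbb C[\lambda]$ and $R=\mathbb C[\lambda]/I$. The zero set of $I$ is the finite set $W\nu$. So the $\hat D_i$ form a regular sequence, and $\mathcal K(\mathbb C[\lambda])$ is a free resolution of $R$. Averaging over $W$ gives $R^W=\mathbb C$.

Let $\mathcal M$ be the algebra of entire scalar functions with polynomial growth on each strip. On $\mathcal O$ and on $\mathcal M$, multiplication by $\lambda_1-c$ is injective. Its cokernel is the corresponding space in $r-1$ variables: restrict to $\lambda_1=c$, and extend back using a Gaussian factor.

Hence $\mathrm{Tor}_j^{\mathbb C[\lambda]}(\mathbb C_\mu,\mathcal O)=0$ for $j>0$ and every point μ, while $\mathrm{Tor}_0$ is given by evaluation at μ. The same holds for $\mathcal M$. Induction along a composition series of $R$ gives
$$H_j\mathcal K(\mathcal O)=0\ \ (j>0),\qquad \mathcal O/I\mathcal O=R\otimes C^\infty(B),\qquad\mathcal M/I\mathcal M=R.\tag2$$
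The last two identifications are by Taylor expansion at the points of $W\nu$.

**Step 2: an approximate retraction.** For $z$ in a vertical strip,
$$\left|\frac{(a-z)_k}{\Gamma(a+z+k)}\right|\le Ce^{C|z|}(1+k)^C .$$
This follows from Stirling's formula and from the bound $|a-z+j|/|a+z+j|\le1+C/j$ for large $j$.

Factor $J(w,\lambda)$ along a reduced expression for $w$. Each indivisible positive root contributes at most one factor. So $\mathbf e(\lambda)J(w,\lambda)$ is entire. On each strip it loses a fixed number of Sobolev derivatives and has norm $O(e^{C|\lambda|})$.

Put $m(\lambda)=Q(\lambda)\mathbf e(\lambda)e^{\langle\lambda,\lambda\rangle}$. Here $Q$ is a polynomial that vanishes on $W\nu\smallsetminus\{\nu\}$, scaled so that $m(\nu)=1/|W_\nu|$, where $W_\nu$ is the stabilizer of ν. Define
$$(\Theta\Psi)(\lambda)=\sum_{w\in W}m(w\lambda)\,J(w^{-1},w\lambda)\,\Psi(w\lambda).$$
The estimate shows that Θ maps $\mathcal O$ to $\mathcal O$. Moreover
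$$\mathcal P_{-\lambda}(\Theta\Psi)(\lambda)=\sum_wm(w\lambda)\,\mathcal P_{-w\lambda}\Psi(w\lambda)$$
is $W$-invariant. Thus $\Theta:\mathcal O\to\hat{\mathcal S}$, and Θ is $\mathbb C[\lambda]^W$-linear.

On $\hat{\mathcal S}$, the map Θ is multiplication by $\bar m(\lambda)=\sum_wm(w\lambda)$, and $\bar m(\nu)=1$. The image of $1-\bar m$ in $R^W=\mathbb C$ is zero. By (2) and averaging,
$$1-\bar m=\sum_ih_i\hat D_i\quad\text{with } h_i\in\mathcal M^W.\tag3$$
The functions $h_i$ preserve $\hat{\mathcal S}$ under multiplication.

**Step 3: positive degrees.** By (3), $\bar m$ acts as the identity on $H_j\mathcal K(\hat{\mathcal S})$. By Step 2 this action factors through $H_j\mathcal K(\mathcal O)$, which is zero for $j>0$.

**Step 4: degree zero.** By (F2), $J(w,\nu)=\mathrm{id}$ for $w\in W_\nu$. So $(\Theta\Psi)(\nu)=\Psi(\nu)$ for all $\Psi\in\mathcal O$, and $F_\nu$ is surjective.

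Now let $\Psi\in\hat{\mathcal S}$ satisfy $\Psi(\nu)=0$. Let $R_\nu$ be the local factor of $R$ at ν, with maximal ideal $\mathfrak m$. Since $R_\nu^{W_\nu}=R^W=\mathbb C$, the spaces $\mathfrak m^k/\mathfrak m^{k+1}$ have no $W_\nu$-invariants for $k\ge1$.

We have $\Psi(w\lambda)=J(w,\lambda)\Psi(\lambda)$, with $J$ holomorphic near ν. Taking $w\in W_\nu$ shows that the lowest nonzero term of Ψ in $R_\nu\otimes C^\infty(B)$ would be $W_\nu$-invariant. So there is no such term. Taking all $w\in W$ then shows that Ψ vanishes in $R\otimes C^\infty(B)$.

By (2), $\Psi\in\sum\hat D_i\mathcal O$. Therefore $\Psi=\Theta\Psi+(1-\bar m)\Psi$ lies in $\sum\hat D_i\hat{\mathcal S}$. ∎

## 3. Rapidly decreasing functions are acyclic

**Lemma 2.** *After replacing Γ by a normal subgroup of finite index, there is $\chi\in C^\infty(X)$ whose translates $\chi_\gamma(x)=\chi(\gamma^{-1}x)$ form a locally finite partition of unity, such that:*

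(a) *$\mathrm{supp}\,\chi$ meets only finitely many of its translates;*

(b) *on $\mathrm{supp}\,\chi_\gamma$ one has $\mathrm{dist}(x,\gamma o)\le C(1+\delta(x))$ and $|\nabla^j\chi_\gamma(x)|\le C_je^{C_j\delta(x)}$.*

*Proof.* The statement passes to products. By Margulis's arithmeticity theorem we may therefore assume that Γ is cocompact, of rank one, or arithmetic. The cocompact case is clear.

In the other cases reduction theory [Bo, GR] gives finitely many Siegel sets whose translates cover $X$. Any finite union Ω of Siegel sets meets only finitely many of its translates. It also satisfies $\mathrm{dist}(x,o)\le C(1+\delta(x))$ for $x\in\Omega$; see [MW, I.2.2].

Choose $\theta\ge0$ that is at least 1 on the covering sets and is supported in larger Siegel sets. Build it from products of cutoff functions in horospherical coordinates, so that its derivatives grow at most exponentially. Put $\chi=\theta/\sum_\gamma\gamma\theta$. ∎

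For a finite-dimensional representation τ of $K$, let $\mathcal S(X,\tau)$ and $\mathcal S(\Gamma\backslash X,\tau)$ be the rapidly decreasing sections of the associated bundles.

**Proposition 3.** *One has $H_j(\Gamma,\mathcal S(X,\tau))=0$ for $j>0$. Summation over Γ identifies $H_0$ with $\mathcal S(\Gamma\backslash X,\tau)$.*

Group homology allows only finite sums, so this needs more than a partition of unity. We compare finite and rapidly decreasing chains by a controlled homotopy, in the spirit of [Me].

*Proof.* Coinvariants of a finite group are exact over $\mathbb C$, so we may assume that χ exists. Put $E=\mathcal S(X,\tau)$, and let $C_n=\mathbb C[\Gamma^{n+1}]$ be the standard resolution.

Give a tuple the size $\ell=\max_i\mathrm{dist}(o,\gamma_io)$. Call an equivariant map $C_n\to C_m$ *tame* if it sends each tuple of size ℓ to a combination of tuples of size $O(1+\ell)$, with total coefficient mass $e^{O(1+\ell)}$.

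Let $\hat C_n(E)$ be the completion of $C_n\otimes_\Gamma E$ consisting of the sums $\sum(1,\gamma_1,\dots,\gamma_n)\otimes u_\gamma$ in which every seminorm of $u_\gamma$ is $O(e^{-k\ell})$ for all $k$. Orbit growth is at most exponential, and so is the growth of the action on each seminorm. Hence tame maps extend continuously to the completions.

**Step 1: completion does not change homology.** Let $[\gamma_0,\dots,\gamma_n]$ be the simplex in $X$ with vertices $\gamma_io$, formed by iterated geodesic coning. Define
$$\varphi(\gamma_0,\dots,\gamma_n)=\sum_{\beta_0,\dots,\beta_n}\Big(\int_{[\gamma_0,\dots,\gamma_n]}\chi_{\beta_0}\,d\chi_{\beta_1}\wedge\dots\wedge d\chi_{\beta_n}\Big)(\beta_0,\dots,\beta_n).$$
By Stokes's theorem and $\sum\chi_\beta=1$, this is an equivariant chain map that preserves the augmentation.

Since $X$ has nonpositive curvature, the simplex lies in the ball of radius ℓ about $o$ and has volume at most $(2\ell)^n$. So φ is tame by (b). The usual inductive formula
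$$h(\gamma_0,\dots,\gamma_n)=\mathrm{cone}_{\gamma_0}\big((1-\varphi-h\partial)(\gamma_0,\dots,\gamma_n)\big)$$
gives tame maps with $\partial h+h\partial=1-\varphi$.

By (a), the tuples $(\beta_0,\dots,\beta_n)$ that occur in φ form finitely many Γ-orbits. So φ maps $\hat C_n(E)$ into the uncompleted space $C_n\otimes_\Gamma E$. It is therefore a homotopy inverse to the inclusion $C_\bullet\otimes_\Gamma E\to\hat C_\bullet(E)$.

**Step 2: the completed complex.** Identify $\hat C_n(E)$ with the Γ-equivariant families of sections $u(\gamma_0,\dots,\gamma_n;x)$ whose derivatives decay faster than every exponential in $\max_i\mathrm{dist}(x,\gamma_io)$. The boundary becomes the alternating sum of the summations over one variable.

Augment this complex by $\mathcal S(\Gamma\backslash X,\tau)$. By (b), the formula
$$(Hu)(\gamma,\gamma_0,\dots,\gamma_n;x)=\chi_\gamma(x)\,u(\gamma_0,\dots,\gamma_n;x)$$
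preserves the decay conditions. It satisfies $\partial H+H\partial=1$. ∎

## 4. Proof of Theorem A

By Propositions 1 and 3, $\mathcal K(\mathcal S(X))$ is a Γ-acyclic resolution of $V_\nu$, with coinvariants $\mathcal K(\mathcal S(\Gamma\backslash X))$. The latter complex has length $r$, and its top homology is the joint kernel of the $D_i$. This proves the isomorphisms.

The isomorphisms are compatible with conjugation, restriction and transfer, hence with Hecke operators. The statement about $H_c^{d-r}$ is Poincaré duality. It remains to describe the periods.

**The differential forms.** There are $G$-equivariant differential operators
$$\eta_j:\mathcal K_j(C^\infty(X))\to\Omega^{d-j}(X;V_\nu),\qquad\eta_0(u)=u\,p_\nu\,dx,\qquad d\eta_j=\eta_{j-1}\partial .$$

To construct them, write $P(\tau)=U(\mathfrak g)\otimes_{U(\mathfrak k)}\tau$. This is a projective $(\mathfrak g,K)$-module, and $\mathrm{End}\,P(\mathbb C)=\mathbb D(X)$. Let $V_{\nu,K}$ be the $K$-finite vectors of $V_\nu$. The map $P(\mathbb C)\to V_{\nu,K}$, $1\mapsto1$, lifts to a chain map from $\mathcal K(P(\mathbb C))$ to the standard resolution $P(\Lambda^\bullet\mathfrak p\otimes V_{\nu,K})$.

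Now apply $C^\infty(G)\otimes_{(\mathfrak g,K)}-$. The target becomes a subcomplex of the $V_\nu$-valued de Rham complex, by the usual identification [BW] and contraction with the volume form. This gives the $\eta_j$. In rank one we may take for $\eta_1$ the Green form $\pm*(u\,dp_\nu-p_\nu\,du)$.

For a cusp form $f$, the form $\eta_r(f)$ is closed.

**The periods.** We may assume that χ exists; the general case follows by taking invariants of a finite group. Let $\mathcal S_0\subset\mathcal S(X)$ consist of the functions supported in finitely many translates of $\mathrm{supp}\,\chi$.

The map $u\mapsto\sum_\gamma\gamma\otimes\chi\cdot\gamma^{-1}u$ exhibits $\mathcal S_0$ as a direct summand of a free $\mathbb C\Gamma$-module. Its coinvariants are $\mathcal S(\Gamma\backslash X)$, with $f$ represented by $\chi f$.

Thus $\mathcal K(\mathcal S_0)$ is a complex of projectives augmented to $V_\nu$. All chain maps over $V_\nu$ from it to acyclic resolutions induce the same map to $H_*(\Gamma,V_\nu)$. The inclusion into $\mathcal K(\mathcal S(X))$ induces our isomorphism. Another such chain map, into $C_\bullet\otimes V_\nu$, integrates $\eta_j(u)$ against the forms $\chi_{\beta_0}d\chi_{\beta_1}\wedge\dots\wedge d\chi_{\beta_j}$. Hence $f$ corresponds to the finite cycle
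$$\pm\sum_{\beta_1,\dots,\beta_r}(1,\beta_1,\dots,\beta_r)\otimes\int_X\chi\,d\chi_{\beta_1}\wedge\dots\wedge d\chi_{\beta_r}\wedge\eta_r(f).$$

In rank one we may instead integrate over the cells of the tessellation of [BCMP]. The finitely supported $V_\nu$-valued cochains that vanish at the cusps compute $H_c^*(X,V_\nu)$. So, indexed by codimension, they form a free resolution of $V_\nu$. Its coinvariants are the equivariant cochains vanishing at the cusps. Integration sends $f$ to the cocycle $c\mapsto\int_c\eta_1(f)$, which is the cocycle of [BCMP].

This complex differs from the parabolic complex only in degree zero, by the vectors fixed by cusp stabilizers. For $d\ge3$ this does not affect $H^{d-1}$. For $d=2$, a fixed vector is a periodic function on $\mathbb R$ of the form $|x|^{-1-2\nu}h(1/x)$, with $h$ smooth at $0$. It vanishes unless $\nu+\frac12\in\mathbb Z_{\le0}$, and those ν are not simple. ∎

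## 5. Proof of Theorem B

We use the Casselman–Wallach theorem that $M\mapsto M^\infty$ is exact [Wa, Ch. 11].

**(i)** Put $\mathcal T(M)=\mathcal S(G)\otimes_{(\mathfrak g,K)}M$, so that $\mathcal T(P(\tau))=\mathcal S(X,\tau)$. Integration, $u\otimes m\mapsto\int u(g)\,gm\,dg$, gives a natural map $\mathcal T(M)\to M^\infty$. Call $M$ *good* if this map is bijective and the left derived functors $L_j\mathcal T(M)$ vanish for $j>0$.

By Kostant and Rallis [KR], $P(\mathbb C)$ is free over $\mathbb D(X)$, and $P(\mathbb C)/\sum D_iP(\mathbb C)$ has the $K$-types of $V_\nu$. By (F2) this quotient equals $V_{\nu,K}$ for simple ν. So $\mathcal K(P(\mathbb C))$ is a projective resolution of $V_{\nu,K}$, and Proposition 1 says that $V_{\nu,K}$ is good.

Extensions of good modules are good. Every maximal ideal of $\mathbb D(X)$ comes from a simple ν. Hence $P(\mathbb C)/\mathfrak iP(\mathbb C)$ is good for every ideal $\mathfrak i$ of finite codimension.

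Let $F$ be a finite-dimensional representation of $G$. Multiplication by its matrix coefficients gives a natural isomorphism $\mathcal T(M\otimes F)\cong\mathcal T(M)\otimes F$. Tensoring with $F$ preserves projectives, so it preserves good modules.

Every $M$ is a quotient of a good module. Indeed, since $G$ is linear, there is such an $F$ with a $K$-map $F\to M$ whose image generates $M$. This map is a $K$-fixed vector of $M\otimes F^*$. By admissibility it is killed by some $\mathfrak i$ of finite codimension. So $M$ is a quotient of $(P(\mathbb C)/\mathfrak iP(\mathbb C))\otimes F$.

Right exactness of $\mathcal T$ now gives $\mathcal T(M)=M^\infty$ for all $M$. Choose an exact sequence $0\to M'\to M_0\to M\to0$ with $M_0$ good. Then
$$L_1\mathcal T(M)=\ker(M'^\infty\to M_0^\infty)=0,\qquad L_{j+1}\mathcal T(M)=L_j\mathcal T(M')\quad(j\ge1).$$
By induction every $M$ is good.

Choose a resolution $P(\tau_\bullet)\to M$ with each $\tau_j$ finite-dimensional. Then $\mathcal S(X,\tau_\bullet)$ resolves $M^\infty$. By Proposition 3, the complex $\mathcal S(\Gamma\backslash X,\tau_\bullet)$ computes $H_*(\Gamma,M^\infty)$. This proves (i).

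**(ii)** Let $\mathfrak J\subset Z(\mathfrak g)$ be the annihilator of $M$. It has finite codimension. The dual of the last complex is $\mathrm{Hom}_{\mathfrak g,K}(P(\tau_\bullet),\mathcal S(\Gamma\backslash G)')$. Let $E^\bullet$ be its subcomplex with values in smooth functions of uniform moderate growth. Both complexes compute groups $\mathrm{Ext}(M,\cdot)$, so $\mathfrak J$ kills their cohomology.

Some nonconstant polynomial in the Casimir operator lies in $\mathfrak J$. It is elliptic, and has an invariant parametrix given by convolution with a compactly supported distribution. Smoothing takes tempered distributions to functions of uniform moderate growth. So this polynomial acts bijectively on the quotient of the two complexes. Its square kills the cohomology of that quotient, which is therefore zero. Thus the two complexes have the same cohomology.

Franke proved that the higher derived functors of $\mathfrak J$-power torsion, computed over $Z(\mathfrak g)$, vanish on the $K$-finite functions of uniform moderate growth on a congruence quotient [Fr, Theorems 7 and 16]. The cohomology of $E^\bullet$ is $\mathfrak J$-torsion. Hence the $\mathfrak J$-power torsion subcomplex $E^\bullet_{\rm tors}$ has the same cohomology.

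The part of $E^j_{\rm tors}$ killed by $\mathfrak J$ is a space of automorphic forms of fixed type, so it is finite-dimensional [HC]. Thus $E^j_{\rm tors}$ embeds in a finite sum of injective hulls of residue fields, and is an Artinian $Z(\mathfrak g)$-module. The cohomology is Artinian and killed by $\mathfrak J$, hence finite-dimensional.

The spaces $\mathcal S(\Gamma\backslash X,\tau_j)$ are Fréchet–Schwartz. By the open mapping theorem for their duals, the dual differentials have closed range. By the closed range theorem, so do the original differentials. Hence $H_j(\Gamma,M^\infty)$ is finite-dimensional.

Finally, compute this homology with a projective resolution of finite type over $\mathbb C\Gamma$. This gives a Fréchet complex with finite-dimensional homology, hence with closed ranges. Its dual computes $H^j(\Gamma,(M^\infty)')$, which is therefore finite-dimensional and Hausdorff. Replacing $M$ by its contragredient completes the proof. ∎

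## 6. Proof of Theorem C

Notation is now as in §1.4, and $\sigma=\mathrm{Re}\,s\ge1$. Let $V$ be the space of smooth functions $v$ on $\mathbb C$ for which $|z|^{-2s}v(1/z)$ is smooth at $0$, with the action (1). This is $V_{s-1}$ twisted by ε.

In rank one, the resolution of Proposition 1 is equivariant under all isometries. So Theorem A identifies the cusp forms of Theorem C with $H_1(\Gamma_\Pi,V)$.

### 6.1 Cycles

Put $V^t=\{v\in V:tv=-v\}$. The square complex dual to the tessellation by Π is contractible and has finite stabilizers. So $H_1(\Gamma_\Pi,V)$ is the middle homology of
$$\bigoplus_{b\sim w}V^b\cap V^w\longrightarrow\bigoplus_tV^t\longrightarrow V.\tag4$$
Cycles are the families $(v_t)$ with $\sum v_t=0$. Boundaries are the families $v_w=\sum_bu_{bw}$, $v_b=-\sum_wu_{bw}$.

Let $\Gamma_w=\langle b:b\sim w\rangle$. It is a free product of groups of order two, and it commutes with $w$. It acts on $\mathrm{int}\,D_w$ as the reflection group of the ideal polygon $I_w$.

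*We may restrict (4) to the subcomplex in which $v_w$ and $u_{bw}$ vanish on $C_w$.* For $\varepsilon=1$ this vanishing is automatic.

For $\varepsilon=-1$, restriction to the white circles identifies the quotient complex with a sum of two-term complexes. The one indexed by $w$ computes the homology of $\Gamma_w$ with coefficients in the sign-twisted principal series on $C_w$. By Theorem A for $\mathbb H^2$, this homology is the kernel and cokernel of $\Delta-s(1-s)$ on rapidly decreasing functions that are odd across all sides of an ideal polygon.

This operator is bijective. It is invertible on $L^2$, because the Dirichlet spectrum lies in $[\frac14,\infty)$ and $s(1-s)\notin(0,\infty)$. For rapidly decreasing data, the solution $u$ has $\Delta^ku\in L^2$ for all $k$, so it has uniform moderate growth. Its constant terms vanish by oddness, so it decays rapidly.

We work with this subcomplex from now on.

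### 6.2 A lemma at the cusps

At a given cusp, choose the coordinate $z=x+iy$ so that the cusp is ∞ and its four faces are
$$b_-:y=0,\qquad b_+:y=1,\qquad w_-:x=0,\qquad w_+:x=a .$$
Put $\tau=b_-b_+$, so that $\tau g(z)=g(z+2i)$. Let $\mathcal G$ be the germs at ∞ of elements of $V$. Let $\mathcal F=|x|^{1-2s}\,\mathbb C[[1/x]]$. All asymptotic expansions below may be differentiated term by term.

**Lemma 4.**

(a) *For $g\in\mathcal G$, the sum $\sum_{n\in\mathbb Z}\tau^ng$ has an asymptotic expansion in $\mathcal F$. The series is independent of $y$, and is the same for $x\to+\infty$ and $x\to-\infty$.*

(b) *Let $v_\pm$ be smooth for large $|z|$ and tend to $0$ at ∞. If $b_\pm v_\pm=-v_\pm$ and $v_++v_-\in\mathcal G$, then $v_\pm\in\mathcal G$.*

*Proof.* We have $\partial_z^j\partial_{\bar z}^k|z|^{-2s}=\pm(s)_j(s)_k\,z^{-j}\bar z^{-k}|z|^{-2s}$, with nonzero constants. So the expansion of $g$ at ∞ is $q(\partial_x,\partial_y)|z|^{-2s}$ for a unique formal power series $q$.

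By Poisson summation, $\sum_n\tau^ng=\frac12\int g\,dy+O(|x|^{-\infty})$. Its expansion is a nonzero constant times $q(\partial_x,0)|x|^{1-2s}$. This proves (a).

For (b), put $g=(1-\tau)v_+=(1+b_-)(v_++v_-)$, which lies in $\mathcal G$. For large $|x|$ the sum $\sum_n\tau^ng$ telescopes to zero. Hence $q(\partial_x,0)=0$, so $q$ is divisible by $1-e^{2\partial_y}$. By Borel's lemma, $g=(1-\tau)g_1+g_2$ with $g_1\in\mathcal G$ and $g_2$ flat at ∞.

Then $v_+-g_1$ equals $\sum_{n\ge0}\tau^ng_2$ for $y\ge0$, and equals $-\sum_{n<0}\tau^ng_2$ for $y\le0$. So it is flat at ∞. ∎

### 6.3 From cycles to period functions

Let $v\in V^w$ vanish on $C_w$, and let $b\sim w$. Put
$$S_wv=\sum_{\gamma\in\Gamma_w}\gamma v,\qquad S_{w,b}v=\sum_{\gamma\text{ not beginning with }b}\gamma v .$$
The second sum runs over reduced words in $\Gamma_w$ and includes the identity.

These series converge smoothly off $C_w$ and off the arc $C_w\smallsetminus\mathrm{int}\,D_b$, respectively. To see this, take $o$ in the face $w$. The relevant points $\gamma o$ accumulate only on the excluded set. On a compact set avoiding it, all derivatives of $\gamma^{-1}$ in the round metric are $O(e^{-\mathrm{dist}(o,\gamma o)})$. The distance from the image of that compact set to $C_w$ satisfies the same bound. Since $v$ vanishes on $C_w$, every $C^k$ norm of $\gamma v$ is $O(e^{-(\sigma+1)\mathrm{dist}(o,\gamma o)})$. This is summable, because $\Gamma_w$ is Fuchsian.

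Sorting words by their first letter gives
$$S_w=(1+b)S_{w,b},\qquad S_w=1+\sum_{b\sim w}bS_{w,b},\qquad S_{w,b}=1+\sum_{b'\sim w,\ b'\ne b}b'S_{w,b'}.\tag5$$

At a cusp $c=\infty$ of $w=w_-$, put
$$g_c(v)=v+\sum_{b\sim w,\ b\ne b_\pm}bS_{w,b}v .$$
This germ lies in $\mathcal G$ and vanishes on $C_w$, so it is $O(|z|^{-2\sigma-1})$. We have
$$S_wv=\sum_{n\in\mathbb Z}\tau^n(1+b_-)g_c(v),\qquad S_{w,b_+}v=\sum_{n\ge0}\tau^n(1+b_-)g_c(v).\tag6$$
On $I_w$ and on $D_{b_+}$ respectively, these sums are $O(|z|^{-2\sigma})$. Hence for a cycle $(v_t)$ the functions
$$\psi_w=S_wv_w,\qquad\psi_b=v_b+\sum_{w\sim b}S_{w,b}v_w\tag7$$
are bounded, and smooth off the cusps.

On $D_b$, the identities (5) give
$$\mathcal L_s\psi=-\sum_{b'\ne b}v_{b'}+\sum_{w\sim b}(S_{w,b}-1)v_w+\sum_{w\not\sim b}(S_w-1)v_w-\sum_{w\not\sim b}S_wv_w .$$
On $I_w$ they give
$$\mathcal L_s\psi=-\sum_bv_b+\sum_{w'}(S_{w'}-1)v_{w'}-\sum_{w'\ne w}S_{w'}v_{w'} .$$
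In both cases
$$\psi-\mathcal L_s\psi=\sum_tv_t.\tag8$$
So a cycle gives a period function.

If $bu=-u$, then pairing γ with $\gamma b$ gives $S_wu=0$, $S_{w,b}u=u$, and $S_{w,b'}u=0$ for $b'\ne b$. So boundaries give $\psi=0$. Thus (7) defines a linear map on $H_1(\Gamma_\Pi,V)$. It clearly commutes with the colour-preserving symmetries.

### 6.4 Injectivity

Suppose that $\psi=0$. Then $S_wv_w=0$ off $C_w$, by its symmetry under $\Gamma_w$ and $w$. By (5), the functions $S_{w,b}v_w$ and $-bS_{w,b}v_w$ agree off $C_w$. They glue to a bounded function $u_{bw}$ that is odd under $b$ and $w$, and smooth off the two points of $C_b\cap C_w$.

By (5) and (7), $v_w=\sum_bu_{bw}$ and $v_b=-\sum_wu_{bw}$. At each cusp of $w$, the first equation shows that $u_{b_+w}+u_{b_-w}\in\mathcal G$. By Lemma 4(b), every $u_{bw}$ is smooth. So the cycle is a boundary.

### 6.5 Surjectivity

Let ψ be a period function.

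**Step 1: derivative bounds.** Fix a cusp ∞. If the face $t$ does not contain it, then $t(\infty)$ is not a cusp. So $t\psi_t$ extends to a germ $g_t\in\mathcal G$.

Let $g$ be the sum of all these $g_t$, and let $g_\pm$ be the sum of those with $t\to b_\pm$. The equations on the two half-planes read $\psi_{b_\pm}=b_\mp\psi_{b_\mp}+g_\pm$. Put $E=g_++b_-g_-$. Since ψ tends to $0$ at ∞, we get $\psi_{b_+}=\sum_{n\ge0}\tau^nE$.

The equations on the two half-strips read
$$\psi_{w_\pm}=w_\mp\psi_{w_\mp}+\Phi,\tag9$$
where
$$\Phi=b_-\psi_{b_-}+b_+\psi_{b_+}+g=\sum_{n\ge0}\tau^nE+\sum_{n<0}\tau^nb_-E+(g-g_+).\tag{10}$$
So the derivatives of Φ of order $j$ are $O(|x|^{1-2\sigma-j})$. From (9),
$$\psi_{w_+}(z)=\sum_{n\ge0}(\Phi+w_-\Phi)(z+2an).\tag{11}$$
The differentiated series converge absolutely. Hence all derivatives of $\psi_{w_+}$ tend to $0$ at ∞. The same holds for $\psi_{w_-}$.

**Step 2: a reflection property.** *We claim that $b\psi_w=\psi_w$ to infinite order along the open arc $A_w=C_b\cap\mathrm{int}\,D_w$, whenever $b\sim w$.*

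Fix $b$. Subtracting the equations on the two sides of $A_w$ gives an identity of jets:
$$(1+b)\psi_b=\psi_w-\sum_{w'\sim b,\ w'\ne w}w'\psi_{w'}.\tag{12}$$
So the jets $j_w=(1-b)\psi_w$ satisfy $j_w=\sum_{w'\sim b,\,w'\ne w}w'j_{w'}$.

Suppose they are not all zero. Let $k$ be their least order of vanishing along $C_b$, and let ϑ be their $k$-th normal coefficient. Then ϑ satisfies the same equation on the circle $C_b$, with $s$ replaced by $s+k$.

At a cusp ∞ this equation gives $\vartheta(x)-\vartheta(x\pm2a)=O(|x|^{-2\sigma-2k})$. By Step 1, ϑ tends to $0$ there. So $\vartheta=O(|x|^{1-2\sigma-2k})$.

Give $C_b$ the round metric centred at an interior point of the face $b$. Let $h$ be $|\vartheta|$ expressed in that metric. Then $h=O(|x|)$ at each cusp. Let $U$ be the circle map that equals $w$ on $A_w$. It satisfies $|U'|>1$ off the cusps, and
$$h(\xi)\le\sum_{U\zeta=\xi}|U'(\zeta)|^{-\sigma-k}\,h(\zeta).\tag{13}$$

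Let $Y_L$ be the circle with the neighbourhoods $|x|>L$ of all its cusps removed. The set $U^{-1}Y_L\smallsetminus Y_L$ lies in the intervals $L<|x|\le L+2a$, which have round length $O(L^{-2})$. Integrating (13) over $Y_L$ gives
$$\int_{Y_L}\big(1-|U'|^{1-\sigma-k}\big)\,h\le O(1/L).$$
If $\sigma+k>1$, this forces $h=0$, a contradiction.

The remaining case is $\sigma=1$, $k=0$. Here $h$ is bounded by hypothesis. Both sides of (13) have the same integral, so (13) is an equality.

Choose a face $w\sim b$ that does not contain the cusp ∞. If $h(w(\infty))>0$, the equality gives $|\vartheta(x)|-|\vartheta(x+2a)|\ge c\,x^{-2}$ for large $x$, with $c>0$. Summing gives $|\vartheta(x)|\ge c'/x$. This contradicts boundedness, which says $\vartheta=O(x^{-2})$.

So $h$ vanishes at $w(\infty)$. By the equality, it vanishes at all iterated $U$-preimages of this point. These are dense: every cylinder arc of $U$ eventually covers the circle, and the cylinder arcs shrink to points. Hence $h=0$, again a contradiction. The claim follows.

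Therefore $\psi_w$ extends to a smooth $\Gamma_w$-invariant function on $\mathrm{int}\,D_w$.

**Step 3: expansions at the cusps.** Use these extensions to define $g_t$ for white $t$. Then $k_\pm=g-g_\pm$ is $b_\pm$-invariant, so
$$b_-E-E=(1-b_-)(k_+-k_-)=(1-\tau)k_+ .$$
Substituting in (10) and telescoping gives $\Phi=\sum_{n\in\mathbb Z}\tau^nE$.

By Lemma 4(a), Φ has the same expansion $\hat\Phi\in\mathcal F$ at both ends of the strip. Its term $|x|^{1-2s}$ is absent, by (9) and boundedness. By (11) and Euler–Maclaurin summation, $\psi_{w_\pm}$ have expansions $P_\pm\in\mathcal F$.

Equation (9) gives $P_+-w_-P_-=\hat\Phi=P_--w_+P_+$. Hence
$$(1+w_+)P_+=(1+w_-)P_- .$$
This series is invariant under both reflections, hence under translation by $2a$. So it is zero.

If $\varepsilon=1$, it follows that $P_-$ contains only terms $|x|^{1-2s}x^{-k}$ with $k$ odd. If $\varepsilon=-1$, then $\psi_{w_-}$ vanishes on $y=0$ by Step 2, so $P_-=0$.

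**Step 4: the white components.** We construct $v_w\in V^w$, vanishing on $C_w$, with $S_wv_w=\psi_w$.

First we find $v$ such that $S_wv$ has the same expansions as $\psi_w$ at all cusps of $w$. For $\varepsilon=-1$ take $v=0$.

For $\varepsilon=1$, let $v\in V^w$ vanish to odd order $k$ along $C_w$, with $k$-th normal coefficient $v_k$. This coefficient can be prescribed arbitrarily. At a cusp $c$, with $w=w_-$,
$$g_c(v)=x^k|z|^{-2s-2k}\big(\mu_c(v_k)+O(1/|z|)\big),$$
where $\mu_c$ is a nonzero finite atomic measure carried by the orbit $\Gamma_wc$. By (6), the expansion of $S_wv$ at $c$ is odd and begins with
$$\mu_c(v_k)\Big(\int_{\mathbb R}(1+y^2)^{-s-k}dy\Big)\,|x|^{1-2s}x^{-k}.$$
The integral equals $\sqrt\pi\,\Gamma(s+k-\frac12)/\Gamma(s+k)$, which is nonzero.

Distinct cusps of $w$ have disjoint $\Gamma_w$-orbits, so the measures $\mu_c$ are linearly independent. We can therefore match the terms $k=1,3,5,\dots$ successively, at all cusps at once. Borel's lemma along $C_w$ then gives the required $v$.

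The remainder $Z=\psi_w-S_wv$ is $\Gamma_w$-invariant on $\mathrm{int}\,D_w$, and is flat at the cusps within $I_w$. Choose a smooth function θ on $\mathrm{int}\,D_w$ whose $\Gamma_w$-translates sum to 1. Take it supported near $I_w$, and equal near each cusp to a compactly supported function of $y$. Then $\theta Z$ extends by zero to an element of $V$. The function $v_w=v+(1-w)(\theta Z)$ has the required properties.

**Step 5: the black components.** Define $v_b$ on $D_b$ by (7). Along $A_w$, equations (5) and (12) give, as jets,
$$(1+b)v_b=\Big(\psi_w-\sum_{w'\sim b,\ w'\ne w}w'\psi_{w'}\Big)-\sum_{w'\sim b}S_{w'}v_{w'}=0 .$$
So $v_b$ extends to a bounded function on the sphere that satisfies $bv_b=-v_b$ and is smooth off the cusps of $b$.

The computation (8) remains valid and gives $\sum_tv_t=0$. Hence $v_{b_+}+v_{b_-}\in\mathcal G$ at each cusp. By Lemma 4(b), every $v_b$ is smooth. Thus $(v_t)$ is a cycle whose period function is ψ. This proves Theorem C. ∎
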